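\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bla}{\boldsymbol{\lambda}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\re}{\mathrm{Re}\,}
\DeclareMathOperator*{\mean}{mean}
\DeclareMathOperator{\diag}{diag}

\title[On the $\GL(n)$-analogue of the PCC]{On the $\GL(n)$-analogue of the pair correlation conjecture\\ via the geometry of numbers}
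\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{abstract}
We consider Montgomery's function $F(\alpha)$ for cusp forms on $\GL(n)$ with primitive nebentypus, averaged over the conductor. Under the Generalized Riemann Hypothesis, we prove the conjectured asymptotic formula for $|\alpha|<n+1$, for every $n\ge2$. This is the full range suggested by the size of the family, and it passes the limit $|\alpha|<2$ of earlier work already for classical modular forms. It follows that a proportion at least $1-1/(3(n+1)^2)$ of the zeros are simple. The main tool is an asymptotic large sieve for $\GL(n)$, proved by a circle method on the space of lattices.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{The Pair Correlation Conjecture}
Working under the Riemann Hypothesis, Montgomery \cite{Mo} conjectured that the differences between ordinates of zeros of $\zeta(s)$, rescaled to unit mean spacing, have density
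\[
1-\left(\frac{\sin\pi u}{\pi u}\right)^2 .
\]
In its strong form, the conjecture says that a weighted Fourier transform $F(\alpha,T)$ of these differences, up to height $T$, tends to $\min\{|\alpha|,1\}$ for every $\alpha\neq0$. Montgomery proved this for $|\alpha|<1$, and deduced that two thirds of the zeros are simple. The value $F(\alpha,T)$ is the mean square of a sum over primes of length $T^{\alpha}$. The known range therefore ends when this sum becomes as long as the average.

\subsection{$q$-analogues and Fourier optimization}
More can be said in a family of $L$-functions that is large compared with its conductors. There are about $Q^2$ primitive Dirichlet characters of conductor $\asymp Q$. Following \"Ozl\"uk \cite{Oz}, and using the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{CIS}, Chandee, Lee, Liu and Radziwi\l\l\ obtained the corresponding range.

\begin{theoremA}[{cf. \cite{CLLR}}]
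Assume the Generalized Riemann Hypothesis. The analogue of Montgomery's function for primitive Dirichlet $L$-functions of conductor $\asymp Q$ tends to $\min\{|\alpha|,1\}$ for $0<|\alpha|<2$.
\end{theoremA}

This shows that $11/12$ of the zeros are simple, a proportion raised to $93.5\%$ in \cite{CGL}. Chandee, Klinger-Logan and Li \cite{CKL} reached the same range $|\alpha|<2$ for holomorphic forms on $\Gamma_1(q)$. The results of \cite{BCL,CLL} for $\Gamma_0(q)$, averaged over $q$, have total Fourier support $4$, which again corresponds to $|\alpha|<2$. We know of no published asymptotic formula beyond this point for a family of $L$-functions over $\Q$.

Outside that range one has bounds on average. Extending the Fourier optimization method of Carneiro, Chandee, Chirre and Milinovich \cite{CCCM}, Quesada-Herrera \cite{QH} showed that, in the families of \cite{CLLR} and \cite{CKL}, the mean of Montgomery's function over a long interval lies between $0.982144$ and $1.077542$. The distance from these numbers to the conjectured value $1$ is governed by the range of $\alpha$. Our aim is to enlarge the range itself.

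\subsection{$\GL(n)$-analogues: an average over cusp forms}
Fix $n\ge2$. By GRH we mean the Riemann Hypothesis for the standard $L$-functions of the unitary cuspidal representations of $\GL_k(\A)$ with $k\le n$, where $\A$ is the adele ring of $\Q$. We do not assume the Ramanujan conjecture.

Let $\mathcal F_n(q)$ be the set of cuspidal representations $\pi$ of $\GL_n(\A)$, with central character trivial on $\R_{>0}$, such that $\pi$ and its central character both have conductor $q$. For $n=1$ this would be the set of primitive characters modulo $q$. For $n=2$ it is the set of newforms with primitive nebentypus.

We count $\pi$ with the harmonic weight of the Kuznetsov formula. Let $U_n$ be the upper unipotent group, and let $\psi(u)=\psi(u_{12}+\dots+u_{n-1,n})$, where $\psi$ is the standard character of $\A/\Q$. Fix a smooth function $f_\infty\neq0$ on $\GL_n(\R)/\R_{>0}$ with $f_\infty(ug)=\psi(u)f_\infty(g)$, compactly supported modulo $U_n(\R)$. Put
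\begin{equation}\label{eq:weight}
\omega(\pi):=\frac{1}{\phi(q)\,\iota(q)}\sum_{\varphi}\bigg|\int_{\R_{>0}U_n(\R)\backslash\GL_n(\R)}f_\infty(g)\int_{U_n(\Q)\backslash U_n(\A)}\varphi(ug)\psi(u)\,\d u\,\d g\bigg|^2 .
\end{equation}
Here $\iota(q)=\#\mathbb P^{n-1}(\Z/q\Z)$, and $\varphi$ runs over an orthonormal basis of the vectors of $\pi$ fixed by $K_1(q)$, the group of matrices in $\GL_n(\widehat\Z)$ with last row $(0,\dots,0,1)$ modulo $q$.

Let $W\neq0$ be smooth and non-negative, with compact support in $(1,2)$. Let $\Phi\neq0$ be smooth and real, with compact support in $(0,\infty)$. Suppose that $\Phi(x)=\Phi(1/x)$, and that its Mellin transform satisfies $\widetilde\Phi(it)\ge0$ for $t\in\R$. Write $\|\Phi\|^2=\int_0^\infty\Phi(x)^2\,\d x/x$. Listing the non-trivial zeros of $L(s,\pi)$ with multiplicity as $\frac12+i\gamma_j$, define
\begin{align*}
N_\Phi(Q)&:=\sum_qW(q/Q)\sum_{\pi\in\mathcal F_n(q)}\omega(\pi)\sum_j\widetilde\Phi(i\gamma_j)^2,\\
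F_n(\alpha,Q)&:=\frac1{N_\Phi(Q)}\sum_qW(q/Q)\sum_{\pi\in\mathcal F_n(q)}\omega(\pi)\Big|\sum_j\widetilde\Phi(i\gamma_j)Q^{i\alpha\gamma_j}\Big|^2 .
\end{align*}

\begin{theorem}\label{thm:main}
Assume GRH. Let $n\ge2$ and $\Delta<n+1$. As $Q\to\infty$, uniformly for $|\alpha|\le\Delta$, we have
\[
F_n(\alpha,Q)=\min\{|\alpha|,1\}+(1+o(1))\,\frac{\Phi(Q^{|\alpha|})^2}{\|\Phi\|^2}\log Q+o(1).
\]
\end{theorem}

The second term is an approximate Dirac mass at the origin. The family has about $Q^{n+1}$ members with bounded archimedean parameters (compare \cite{BM}). Thus Theorem \ref{thm:main} reaches, in every degree, the point at which the sums over primes become as long as the family is large.

To state some consequences, put
\[
\mathcal R(g):=\frac1{N_\Phi(Q)}\sum_qW(q/Q)\sum_{\pi\in\mathcal F_n(q)}\omega(\pi)\sum_{j\ne j'}g\left(\frac{(\gamma_j-\gamma_{j'})\log Q}{2\pi}\right)\widetilde\Phi(i\gamma_j)\widetilde\Phi(i\gamma_{j'}),
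\]
and let $c_0:=\min_{x\neq0}(\sin x)/x=-0.2172336\ldots$

\begin{corollary}\label{cor}
Assume GRH and let $n\ge2$. The following hold as $Q\to\infty$.
\begin{enumerate}
\item[(i)] For every fixed $\beta>0$,
\[
\bigg|\mathcal R(\mathbf 1_{[-\beta,\beta]})-\int_{-\beta}^{\beta}\Big\{1-\Big(\frac{\sin\pi u}{\pi u}\Big)^2\Big\}\,\d u\bigg|\le\frac1{n+1}+o(1).
\]
\item[(ii)] Simple zeros account for a proportion at least $1-\frac1{3(n+1)^2}-o(1)$ of $N_\Phi(Q)$.
\item[(iii)] Given $b\ge1$ and $\varepsilon>0$, every sufficiently large fixed $\ell$ satisfies
\[
1+\frac{c_0}{3(n+1)^2}-\varepsilon+o(1)\le\frac1\ell\int_b^{b+\ell}F_n(\alpha,Q)\,\d\alpha\le1+\frac1{3(n+1)^2}+\varepsilon+o(1).
\]
\end{enumerate}
\end{corollary}

In particular, the Pair Correlation Conjecture holds with no restriction on the support if we let $Q\to\infty$ and then $n\to\infty$. At the other end, the case $n=2$ has a classical form.

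\begin{theorem}\label{thm:hol}
Assume GRH and fix $k\ge3$. Theorem \ref{thm:main} and Corollary \ref{cor} hold, with $n=2$, for the normalized holomorphic newforms $\varphi$ of weight $k$, level $q$ and primitive nebentypus, counted with weight $1/(\phi(q)\|\varphi\|^2)$. Here $\|\varphi\|$ is the Petersson norm on $\Gamma_0(q)\backslash\mathbb H$.
\end{theorem}

For these forms the conjecture therefore holds when $|\alpha|<3$. At least $26/27=96.29\ldots\%$ of their zeros are simple, and the long averages lie between $0.991954$ and $1.037038$.

The proof does not use Kloosterman sums. In Section \ref{sec:poincare}, we state our asymptotic large sieve and write Poincar\'e series as sums over the vectors $y$ of a lattice. The average over the family then detects pairs with $y'-y=qu$. In Section \ref{sec:als}, we sum over $q$ with $u$ fixed, as in the complementary divisor trick of \cite{CIS}. This confines a trigonometric polynomial to thin neighbourhoods of rational hyperplanes in a torus. By transference, these neighbourhoods lie close to torsion points of small order. At such points the polynomial is again a Poincar\'e series, now of small level, and GRH bounds it. In Section \ref{sec:zeros} we pass to the zeros, and in Section \ref{sec:fourier} we prove Corollary \ref{cor} and Theorem \ref{thm:hol}.

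\begin{remark}
For fixed $n$, the conjecture remains open when $|\alpha|\ge n+1$, and we prove nothing new about $\zeta(s)$ itself. We use GRH to bound Dirichlet polynomials, and not only to make the $\gamma_j$ real. So the method of \cite{AF}, which made Montgomery's two thirds unconditional, does not by itself remove it.
\end{remark}

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, $\mathbf e_k=(0,\dots,0,1)$ and $[\GL_k]=\GL_k(\Q)\backslash\GL_k(\A)$. For $g\in\GL_k(\A)$, $g_\infty$ and $g_f$ are its real and finite parts. The groups $\GL_k(\widehat\Z)$, $U_k(\widehat\Z)$ and $\A/\Q$ have measure $1$. Integrals modulo $\R_{>0}$ are taken over a slab where $\log|\det g|$ ranges over an interval of length $1$. We denote by $\phi^*(q)$ the number of primitive characters modulo $q$, and by $\tau_n$ the $n$-fold divisor function. The number $\varepsilon>0$ is arbitrarily small, and may change from line to line. Unless stated otherwise, implied constants may depend on $n$, $\varepsilon$, $\delta$, $\Delta$, $W$, $\Phi$ and $f_\infty$.

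\section{Poincar\'e series and lattices}\label{sec:poincare}
\subsection{Hecke polynomials}
For $0\le k\le n$, let $\mathcal H_k$ be the tensor product, over all primes $p$, of the algebras of symmetric polynomials in $x_{p,1},\dots,x_{p,k}$. It has a basis $s_\m$ indexed by tuples $\m=(m_1,\dots,m_k)$ of positive integers with $m_k\mid\dots\mid m_1$. The $p$-factor of $s_\m$ is the Schur polynomial of the partition $(v_p(m_1),\dots,v_p(m_k))$. Put $|\m|=m_1\cdots m_k$. We say that $H=\sum c(\m)s_\m$ has \emph{length} at most $Z$ (or $\asymp Z$) if every $\m$ occurring in it has $|\m|\le Z$ (or $|\m|\asymp Z$).

Let $\|H\|^2=\sum|c(\m)|^2$. This is the mean of $|H|^2$ when the $x_{p,i}$ are the eigenvalues of independent Haar-distributed matrices in $\mathrm U(k)$. For $k=n$, let $\E_q$ denote the same mean, except that for $p\mid q$ we take $x_{p,n}=0$ and a matrix in $\mathrm U(n-1)$. Then
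\begin{equation}\label{eq:model}
\E_q\big[H\overline{H'}\big]=\sum_{(m_n,q)=1}c(\m)\overline{c'(\m)} .
\end{equation}

We define $H(\pi)$ by substituting for the $x_{p,i}$ the parameters of the Euler factor of $L(s,\pi)$ at $p$, some of which may be zero. Define $\bla(m),\bmu(m)\in\mathcal H_k$ by
\[
\sum_m\frac{\bla(m)}{m^s}=\prod_{p,i}\Big(1-\frac{x_{p,i}}{p^s}\Big)^{-1},\qquad
\sum_m\frac{\bmu(m)}{m^s}=\prod_{p,i}\Big(1-\frac{x_{p,i}}{p^s}\Big).
\]
Thus $\bla(m)=s_{(m,1,\dots,1)}$. The values at $\pi$ are the coefficients $\lambda_\pi(m)$ of $L(s,\pi)$ and $\mu_\pi(m)$ of $1/L(s,\pi)$. On unitary matrices both polynomials are bounded by $\tau_n(m)$, so $\|\bmu(d)H\|\le\tau_n(d)\|H\|$.

Call $G\in\mathcal H_n$ \emph{admissible of type} $(N,Y)$ if $G=MB$, where
\begin{equation}\label{eq:adm}
M=\sum_d\frac{\bmu(d)}{\sqrt d}V\Big(\frac dD\Big),\qquad B=\sum_{Y\le m<2Y}b_m\bla(m),\qquad DY\asymp N .
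\end{equation}
Here $Y\ge1$, $\sum|b_m|^2\le1$, and $V$ is smooth and supported in $[\frac12,2]$, with $|V|,|V'|,|V''|\le1$. Such a $G$ has length $\asymp N$. Terms with different values of $dm$ are orthogonal, so $\|G\|\ll N^\varepsilon$. The following is our asymptotic large sieve.

\begin{theorem}\label{thm:als}
Assume GRH. There is $c=c(n)>0$ with the following property. Let $0<\delta<1$, and let $G$ and $G'$ be admissible of types $(N,Y)$ and $(N,Y')$, with $N\ll Q^{n+1-\delta}$ and $Y,Y'\ll Q^{1-\delta}$. Then
\begin{equation}\label{eq:als}
\sum_qW(q/Q)\sum_{\pi\in\mathcal F_n(q)}\omega(\pi)G(\pi)\overline{G'(\pi)}
=\|f_\infty\|^2\sum_qW(q/Q)\frac{\phi^*(q)}{\phi(q)}\,\E_q\big[G\overline{G'}\big]+O(Q^{1-c\delta}).
\end{equation}
\end{theorem}

For comparison, Blomer \cite[Theorem 4]{Bl} has a sharp upper bound on $\GL(n)$ for arbitrary coefficients of length up to the level. The upper bounds of \cite{TZ,PT} are sharp for very long sums.

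\subsection{Sums over lattice vectors}
We use three standard facts (see \cite{Ca}) about a lattice $\Gamma$ with successive minima $\lambda_i$. Its covolume is $\asymp\prod\lambda_i$. The minima of its dual $\Gamma^*$ are $\asymp1/\lambda_i$, in reverse order. Finally,
\begin{equation}\label{eq:count}
\#\{x\in\Gamma:|x|\le R\}\asymp\prod_i(1+R/\lambda_i).
\end{equation}
The \emph{content} of $y\in\Gamma\setminus\{0\}$ is the largest integer $t$ with $y\in t\Gamma$.

Let $f_\m$ be the function on $\GL_k(\A_f)$ given by
\[
f_\m(u\diag(\m)\kappa)=\psi(u)\prod_{i<j}(m_j/m_i)^{1/2}\qquad(u\in U_k(\A_f),\ \kappa\in\GL_k(\widehat\Z)),
\]
and zero elsewhere. These functions are orthonormal on $U_k(\A_f)\backslash\GL_k(\A_f)$. For $H=\sum c(\m)s_\m$, put $f_H=\sum c(\m)f_\m$. A \emph{test function} is a smooth $h$ on $\GL_k(\R)$ with $h(ug)=\psi(u)h(g)$, compactly supported modulo $U_k(\R)$.

To $g\in[\GL_k]$ we attach the lattice of row vectors
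\[
\Lambda_g:=\{wg_\infty:\ w\in\Q^k,\ wg_f\in\widehat\Z^k\},
\]
which has covolume $|\det g|$. The map $wg_\infty\mapsto wg_f$ identifies $\Lambda_g/r\Lambda_g$ with $(\Z/r\Z)^k$. For $f=h\otimes f_H$ and $y=wg_\infty$, let
\[
c_g(y):=\sum_{\substack{\gamma\in U_k(\Q)\backslash\GL_k(\Q)\\ \mathbf e_k\gamma=w}}f(\gamma g).
\]
For a function $\xi$ on $(\Z/r\Z)^k$, and for $v\in\R^k/\Lambda_g^*$, define
\[
\PP(f,\xi)(g):=\sum_{y\in\Lambda_g}c_g(y)\xi(y),\qquad S_g(v):=\sum_{y\in\Lambda_g}c_g(y)e(y\cdot v).
\]
The first is the Poincar\'e series formed from $f(g)\xi(\mathbf e_kg_f)$. It is smooth and compactly supported on $[\GL_k]$.

We shall use the mirabolic unfolding of Rankin--Selberg theory \cite{JS}. The vectors $w\neq0$ form one orbit under $\GL_k(\Q)$. Hence, by the Iwasawa decomposition, any $\Theta\ge0$ on $[\GL_k]$ satisfies
\begin{multline}\label{eq:unfold}
\int_{[\GL_k]}\sum_y|c_g(y)|^2\,\Theta(g)\,\d g\\
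=\iint\int_{[\GL_{k-1}]}\int_{(\A/\Q)^{k-1}}\Big|\sum_\gamma f^{z\kappa}(\gamma g')\psi(\mathbf e_{k-1}\gamma x)\Big|^2\,\Theta\left(\begin{pmatrix}g'&x\\0&1\end{pmatrix}z\kappa\right)\d x\,\d g'\,\d^\times z\,\d\kappa .
\end{multline}
Here $z\in\A^\times$, $\kappa$ lies in the standard maximal compact subgroup, $\gamma\in U_{k-1}(\Q)\backslash\GL_{k-1}(\Q)$, and $f^{z\kappa}(g')=|\det g'|^{-1/2}f(\diag(g',1)z\kappa)$. Suppose that $\Theta$ is right $\GL_k(\widehat\Z)$-invariant. By strong approximation we may then take $x=g'v$, with $v$ real and averaged modulo $\Lambda_{g'}^*$. The inner sum becomes the polynomial $S_{g'}(v)$ attached to $f^{z\kappa}$.

The function $f^{z\kappa}$ vanishes unless $z_f\in t\widehat\Z^\times$ for a positive integer $t$. In that case
\begin{equation}\label{eq:restrict}
f^{z\kappa}=h^{z_\infty\kappa_\infty}\otimes f_{H^{[t]}} .
\end{equation}
The linear map $H\mapsto H^{[t]}$, from $\mathcal H_k$ to $\mathcal H_{k-1}$, sends $s_\m$ to $s_{(m_1/t,\dots,m_{k-1}/t)}$ if $m_k=t$, and to $0$ otherwise. It does not increase norms, and it divides lengths by $t^k$. At a prime $p\nmid t$ it is the ring homomorphism $x_{p,k}\mapsto0$. The test functions $h^{z_\infty\kappa_\infty}$ vanish unless $|z_\infty|\asymp1$. They have a common compact support modulo $U_{k-1}(\R)$, and uniformly bounded derivatives.

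\begin{lemma}\label{lem:lattice}
Let $f=h\otimes f_H$, where $H\in\mathcal H_k$ has length at most $Z$. The following hold, with $C_0$ and the implied constants depending only on the support of $h$.
\begin{enumerate}
\item[(i)] If $\m$ contributes to $c_g(y)$, then $|y|\le C_0$ and $y$ has content $m_k$. Moreover, $\Lambda_g$ has successive minima $O(1)$ and covolume $\asymp1/|\m|$.
\item[(ii)] For such $g$, each class modulo $r\Lambda_g$ contains $O(1+Z/r)$ vectors of norm at most $C_0$.
\item[(iii)] We have $\int_{[\GL_k]}\sum_y|c_g(y)|^2\,\d g=\int_{U_k(\A)\backslash\GL_k(\A)}|f|^2=\|h\|^2\|H\|^2$. The first equality persists if a bounded function of $|\det g|$ is inserted on both sides.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h(\gamma g_\infty)f_\m(\gamma g_f)\ne0$, then $\gamma g=u\cdot(g_0,\diag(\m)\kappa)$ with $g_0$ in a fixed compact set. After changing $\gamma$ by an element of $U_k(\Q)$, we may assume that $u_\infty$ is bounded and $u_f$ is integral. Then $y=\mathbf e_kg_0$ and $\mathbf e_k\gamma g_f=m_k\mathbf e_k\kappa$. Also $\Lambda_g$ contains $\Z^ku_\infty g_0$ with index $|\m|$. This proves (i).

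For (ii), two vectors in the same class differ by $ru$, with $u\in\Lambda_g$ and $|u|\le2C_0/r$. Since all $\lambda_i\ll1$ and $\prod\lambda_i\gg1/Z$, \eqref{eq:count} gives $O(1+Z/r)$ choices of $u$.

For (iii), note that \eqref{eq:unfold} holds for any bounded $\psi$-equivariant $f$ that is compactly supported modulo $U_k(\A)$, if we sum over all $w\neq0$. Take $\Theta=1$ and apply Parseval's identity in $x$. This expresses the left side in rank $k$ as the integral over $z,\kappa$ of the left side in rank $k-1$. The integral of $|f|^2$ obeys the same recursion, and the case $k=0$ is trivial.
\end{proof}

\subsection{The input from GRH}
The spectral decomposition of $L^2([\GL_k])$ gives
\[
\|\PP\|^2=\int\sum_{\varphi}\Big|\int_{[\GL_k]}\PP\,\varphi\Big|^2\,\d\pi ,
\]
where $\varphi$ runs over an orthonormal basis of $\pi$; see \cite{MW2}. We call the measure on the right the \emph{spectral measure} of $\PP$. For a Poincar\'e series, the inner integral unfolds to the Whittaker function of $\varphi$, so only generic $\pi$ contribute. By \cite{MW}, these are isobaric sums $\sigma_1\boxplus\dots\boxplus\sigma_j$ of \emph{unitary} cuspidal representations.

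The spherical Whittaker function of $\pi_p$ is a multiple of $\sum s_\m(\pi)\overline{f_\m}$, where $\m$ runs over tuples of powers of $p$. This is Shintani's formula \cite{Sh}. Hence, if $\xi$ has modulus $r$ and $H_0$ involves only primes not dividing $r$, then
\begin{equation}\label{eq:hecke}
\int\PP(h\otimes f_{H_0H},\xi)\,\varphi=H_0(\pi)\int\PP(h\otimes f_H,\xi)\,\varphi .
\end{equation}

Let $\cc(\pi)$ be $2$ plus the norm of the infinitesimal character of $\pi_\infty$. The shifts in the gamma factors of $L(s,\pi)$ are $O(\cc(\pi))$. By \cite{LRS,MS}, their real parts are at least $-\frac12+\frac1{n^2+1}$, and the parameters at $p$ are at most $p^{1/2}$ in modulus.

Applying a bi-invariant differential operator $\mathcal D$ to $h$ multiplies the spectral measure by $|\mathcal D(\pi)|^2$. Here $\mathcal D(\pi)$ can be any symmetric polynomial in the infinitesimal character. For each $A$ there are therefore finitely many $\mathcal D$ with
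\begin{equation}\label{eq:casimir}
\cc(\pi)^A\ll\sum_{\mathcal D}|\mathcal D(\pi)|^2 .
\end{equation}
So an upper bound valid for every $h$, or every $f_\infty$, remains valid with $\cc(\pi)^A$ inserted.

Write $M^{(\ell)}$ for any sum like $M$ in \eqref{eq:adm}, in any rank $k\le n$, restricted to $(d,\ell)=1$. Suppose that $D$, $\ell$ and the conductor of the generic representation $\pi$ are $Q^{O(1)}$. Then GRH gives
\begin{equation}\label{eq:grh}
M^{(\ell)}(\pi)\ll(Q\,\cc(\pi))^\varepsilon .
\end{equation}
Indeed, $\log L(s,\pi)\ll1$ for $\re s\ge2$. Littlewood's argument (Borel--Carath\'eodory and the three circles theorem) then gives $1/L(\frac12+\varepsilon+it,\pi)\ll(Q\,\cc(\pi)(1+|t|))^{\varepsilon}$. The Euler factors at $p\mid\ell$ cost at most $\prod_{p\mid\ell}(1-p^{-\varepsilon})^{-n}\ll\ell^\varepsilon$. Mellin inversion yields \eqref{eq:grh}.

\begin{lemma}\label{lem:schur}
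Assume GRH. Let $r\mid\ell$ and $D,\ell\le Q^{O(1)}$. Let $\xi$ run over a finite set of functions modulo $r$, and put $\KK(y,y')=\sum_\xi\xi(y)\overline{\xi(y')}$. Let $h\ll1$ be a test function with fixed support, whose derivatives of each fixed order are $Q^{O(1)}$. Let $H\in\mathcal H_k$, and suppose that $\sum_{|y'|\le C_0}|\KK(y,y')|\le K$ for all pairs $(g,y)$ allowed for $H$ by Lemma \ref{lem:lattice}(i). Then
\[
\sum_\xi\|\PP(h\otimes f_{M^{(\ell)}H},\xi)\|^2\ll Q^\varepsilon K\|H\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the sum of the spectral measures of the $\PP(h\otimes f_H,\xi)$. The stabilizer of a vector modulo $r$ contains a conjugate of $K_1(r)$, so $\nu$ is supported on conductors dividing $r$. By Schur's test and Lemma \ref{lem:lattice}(iii),
\[
\int\d\nu=\int\sum_{y,y'}c_g(y)\overline{c_g(y')}\KK(y,y')\,\d g\ll K\|H\|^2 .
\]
The same argument for the functions $\mathcal Dh$ gives $\int\cc(\pi)^2\,\d\nu\ll Q^{O(1)}K\|H\|^2$. By \eqref{eq:hecke}, the sum to be bounded is $\int|M^{(\ell)}(\pi)|^2\,\d\nu$. Now apply \eqref{eq:grh} and H\"older's inequality.
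\end{proof}

To use this for an admissible $G$, we separate the part $d_0$ of $d$ composed of primes dividing $\ell$:
\begin{equation}\label{eq:split}
G=\sum_{d_0\mid\ell^\infty}d_0^{-1/2}\,M_{d_0}^{(\ell)}\cdot\bmu(d_0)B .
\end{equation}
Here $M_{d_0}^{(\ell)}$ has $D/d_0$ in place of $D$. There are at most $(n+1)^{\#\{p\mid\ell\}}\ll Q^\varepsilon$ non-zero terms. The polynomial $\bmu(d_0)B$ has norm $O(Q^\varepsilon)$ and length at most $2d_0Y$. By Pieri's rule, and since $n\ge2$, it involves only tuples with $m_n\mid d_0$.

\section{The asymptotic large sieve}\label{sec:als}
In this section we prove Theorem \ref{thm:als}.

\subsection{Major arcs}
Let $\Theta_X(g)=\#\{a\in\Lambda_g^*:0<|a|\le X\}$. For $g\in\GL_k(\A)$ and $v\in\R^k$, the matrix $\left(\begin{smallmatrix}g&gv\\0&1\end{smallmatrix}\right)$ has lattice and dual lattice
\[
\Lambda_{g,v}=\{(u,u\cdot v+j):u\in\Lambda_g,\ j\in\Z\},\qquad
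\Lambda_{g,v}^*=\{(a-rv,r):a\in\Lambda_g^*,\ r\in\Z\}.
\]
Write $\Theta_X(g,v)$ for the value of $\Theta_X$ at this matrix, and put
\[
\mathcal M_k(f,X):=\int_{[\GL_k]}\ \mean_{v\in\R^k/\Lambda_g^*}|S_g(v)|^2\,\Theta_X(g,v)\,\d g .
\]

\begin{lemma}\label{lem:major}
Assume GRH. Let $h$ be a fixed test function, let $G$ be admissible of type $(N,Y)$, and let $N,X\le Q^{O(1)}$. Then
\[
\mathcal M_n(h\otimes f_G,X)\ll Q^\varepsilon\,\frac{X^{n+1}+X^nY}{N}.
\]
\end{lemma}

\begin{proof}
Consider $\mathcal M_k(h\otimes f_H,X)$ for any $H$ of length $\asymp Z$, and split $\Theta_X(g,v)$ according to $r$. By Lemma \ref{lem:lattice}(i), the torus has volume $\asymp Z$. So the terms $\pm r$, with $1\le r\le X$, contribute
\[
\ll\frac1Z\int_{|x|\le X/r}\int_{[\GL_k]}\sum_{a\in\Lambda_g^*/r\Lambda_g^*}\Big|S_g\Big(\frac ar+x\Big)\Big|^2\,\d g\,\d x .
\]
By orthogonality of characters modulo $r$, this is
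\begin{equation}\label{eq:arcs}
\ll\frac{X^k}{Z}\sup_{|x|\le X}\sum_\xi\|\PP(h_x\otimes f_H,\xi)\|^2,
\end{equation}
where $h_x(g)=h(g)e(\mathbf e_kgx)$ and $\xi$ runs over the indicators of the classes modulo $r$.

The terms with $r=0$ give the left side of \eqref{eq:unfold}, with $\Theta=\Theta_X$. Right multiplication by $z\kappa$ rotates the dual lattice and dilates it by $t/|z_\infty|$. By \eqref{eq:restrict}, these terms therefore equal
\[
\sum_{t\ge1}\iint\mathcal M_{k-1}\big(h^{z_\infty\kappa_\infty}\otimes f_{H^{[t]}},\ |z_\infty|X/t\big)\,\d^\times z_\infty\,\d\kappa_\infty .
\]

Start from rank $n$ and iterate down to rank $0$, where there is no term $r=0$. (In rank $0$ all the objects are scalars, and Lemma \ref{lem:schur} is trivial.) On reaching rank $k$ we have chosen integers $t_n,\dots,t_{k+1}$. Put $T=\prod t_i$ and $T'=\prod t_i^{\,i}$. The radius is now $\asymp X/T$, and the polynomial $G^{[t_n]\cdots[t_{k+1}]}$ has length $\asymp N/T'$.

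For a given $r$, use \eqref{eq:split} with $\ell=rT$. Each map $[t_i]$ is a homomorphism at the primes not dividing $\ell$, so it commutes with multiplication by $M_{d_0}^{(\ell)}$. The other factor $(\bmu(d_0)B)^{[t_n]\cdots[t_{k+1}]}$ has norm $O(Q^\varepsilon)$ and length at most $2d_0Y/T'$. In particular, it vanishes unless $T'\le2d_0Y$. Apply Lemma \ref{lem:schur} in \eqref{eq:arcs}, with $K\ll1+d_0Y/(T'r)$ from Lemma \ref{lem:lattice}(ii). The terms of rank $k$ with these $t_i$ contribute
\[
\ll Q^\varepsilon\,\frac{T'}{N}\Big(\frac XT\Big)^k\sum_{1\le r\ll X/T}\ \max_{d_0\ge\max\{1,\,T'/(2Y)\}}\Big(\frac1{d_0}+\frac Y{T'r}\Big).
\]
For $k=n$ we have $T=T'=1$, and this is the stated bound. For $k<n$ it is $\ll Q^\varepsilon(X/T)^{k+1}Y/N$, and it vanishes unless $T\ll X$. Summing over the $t_i$ gives $O(Q^\varepsilon X^nY/N)$.
\end{proof}

The next lemma is a counting form of the transference principle of Khintchine and Mahler.

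\begin{lemma}\label{lem:transfer}
Let $\Gamma\subset\R^{n+1}$ be a lattice whose dual has covolume $\eta^n\le1$. For a suitable $C_1=C_1(n)$,
\[
\#\{x\in\Gamma:0<|x|\le2\}\ll\#\{x\in\Gamma^*:0<|x|\le C_1\eta\}.
\]
\end{lemma}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_{n+1}$ be the minima of $\Gamma^*$. We may assume that the left side is non-zero, so that $\lambda_{n+1}\gg1$. Then $\lambda_1\ll\eta$, and the right side is non-zero if $C_1$ is large. By \eqref{eq:count}, the left side is
\[
\ll\lambda_{n+1}\prod_{i\le n}(1+\lambda_i)\asymp\eta^n\prod_{i\le n}\Big(1+\frac1{\lambda_i}\Big)\le\prod_{i\le n}\Big(1+\frac\eta{\lambda_i}\Big).
\]
A second use of \eqref{eq:count} completes the proof.
\end{proof}

\subsection{The whole spectrum}\label{sec:whole}
Let $\chi$ be primitive modulo $q$. Define $\xi_\chi(y)=\chi(y_n)$ if $y_1\equiv\dots\equiv y_{n-1}\equiv0\pmod q$, and $\xi_\chi(y)=0$ otherwise. Let $\omega_\chi$ be $\iota(q)/\phi(q)$ times the spectral measure of $\PP(f_\infty\otimes f_1,\xi_\chi)$ on $[\GL_n]/\R_{>0}$.

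Every $\pi$ that occurs has a $K_1(q)$-fixed vector, and has a central character of conductor $q$ determined by $\chi$. Hence $\pi$ has conductor exactly $q$, and its $K_1(q)$-fixed vectors are newvectors at the finite places \cite{JPSS}. The support of $\xi_\chi(\mathbf e_n\kappa)$ in $\GL_n(\widehat\Z)$ has measure $1/\iota(q)$. Unfolding therefore shows that the cuspidal part of $\sum_\chi\omega_\chi$ consists of the masses \eqref{eq:weight} on $\mathcal F_n(q)$.

Miyauchi \cite[Theorem 4.1]{Mi} showed that Shintani's formula holds for newvectors at the matrices $\diag(\m)$ with $m_n=1$. If $p\mid(m_n,q)$, then both $f_\m(g)\xi_\chi(\mathbf e_ng)$ and $s_\m(\pi)$ vanish. Thus replacing $f_1$ by $f_G$ multiplies the spectral coefficients by $G(\pi)$, with no coprimality condition.

Now sum over the $\iota(q)$ translates of $\xi_\chi$, one for each line modulo $q$. All give the same inner product, and we obtain
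\begin{equation}\label{eq:trace}
\int G(\pi)\overline{G'(\pi)}\,\d\omega_\chi=\int_{[\GL_n]/\R_{>0}}\sum_{y,y'}c_g(y)\overline{c'_g(y')}\,\KK_\chi(y,y')\,\d g,
\end{equation}
where $c_g$ and $c'_g$ are attached to $f_\infty\otimes f_G$ and $f_\infty\otimes f_{G'}$, and
\[
\KK_\chi(y,y')=\frac1{\phi(q)}\sum_{\substack{z\in(\Z/q\Z)^\times\\ y'\equiv zy\ (q)}}\overline{\chi(z)} .
\]
The formula for $\KK_\chi$ is also correct when the content of $y$ is not coprime to $q$, since it then gives $0$ by the primitivity of $\chi$.

We integrate over the slab $0\le\log(N|\det g|)\le1$. There $f_\infty$ is only evaluated at matrices of determinant $\asymp1$, so it may be replaced by a fixed test function $h$. In upper bounds we may then extend the integral to $[\GL_n]$.

Let $\KK_q$ be the sum of $\KK_\chi$ over primitive $\chi$. By M\"obius inversion, $\KK_q=\sum_{jr=q}\mu(j)\KK_{j,r}$, where
\[
\KK_{j,r}(y,y')=\frac{\phi(r)}{\phi(q)}\,\#\{z\in(\Z/q\Z)^\times:\ z\equiv1\ (r),\ y'\equiv zy\ (q)\}.
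\]
This is the kernel of an orthogonal projection, so it has the form required in Lemma \ref{lem:schur}. If $y$ has content $t$, then
\begin{equation}\label{eq:stab}
0\le\KK_{j,r}(y,y')\le(t,q)/\phi(j).
\end{equation}
Put $J=Q^{\delta/(n(2n+8))}$. We sum \eqref{eq:trace} over $\chi$, and over $q$ with weight $W(q/Q)$. There are three kinds of terms.

\medskip
\noindent\textit{Terms with $j>J$.} By Cauchy--Schwarz we may take $G'=G$. Use \eqref{eq:split} with $\ell=q$, and Lemma \ref{lem:schur}. By Lemma \ref{lem:lattice}(ii) modulo $q$, we may take $K\ll1+d_0Y/q$. By the same lemma modulo $r$, and \eqref{eq:stab} with $t\mid d_0$, we may instead take $K\ll(1+d_0Y/r)\,d_0/\phi(j)$. Use the first bound if $d_0>J$, and the second otherwise. In both cases
\[
K/d_0\ll Q^\varepsilon(1/J+JY/Q)\ll Q^\varepsilon/J .
\]
So these terms contribute $O(Q^{1+\varepsilon}/J)$.

\medskip
\noindent\textit{Terms with $j\le J$ and $y=y'$.} Here $\KK_{j,r}(y,y)$ depends only on the content $t$ of $y$. We have $\sum_{q\le2Q}(t,q)\le2Q\tau_2(t)$. By \eqref{eq:stab} and Lemma \ref{lem:lattice}(iii), we may thus restore the values $j>J$ at a cost of $O(Q^{1+\varepsilon}/J)$. Now $\KK_q(y,y)$ equals $\phi^*(q)/\phi(q)$ if $(t,q)=1$, and $0$ otherwise. Apply Lemma \ref{lem:lattice}(iii), in polarized form, to the parts of $G$ and $G'$ with $m_n=t$. By \eqref{eq:model}, we obtain the main term of \eqref{eq:als}.

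\medskip
\noindent\textit{Terms with $j\le J$ and $y\ne y'$.} Fix $j$ and $g$. Write $y'=y+ru$ with $u\in\Lambda_g$, so that $0<|u|\le2C_0J/Q$. Putting $z=1+\nu r$, we find
\[
\KK_{j,r}(y,y+ru)=\frac{\#\{\nu\bmod j:\ (1+\nu r,j)=1,\ u\equiv\nu y\ (j)\}}{\#\{\nu\bmod j:\ (1+\nu r,j)=1\}} .
\]
This is a function of $(r,u,y)$ modulo $j$, bounded by $1$. It is therefore a combination of $j^{2n+1}$ characters $e((ra_0+u\cdot a_1+y\cdot a_2)/j)$, with coefficients bounded by $1$. Here $a_0\in\Z$ and $a_1,a_2\in\Lambda_g^*$. One such character contributes
\begin{equation}\label{eq:circle}
\mean_v\ S_g\Big(v+\frac{a_2}j\Big)\overline{S'_g(v)}\sum_{0<|u|\le2C_0J/Q}e\Big(\frac{u\cdot a_1}j\Big)\sum_rW\Big(\frac{jr}Q\Big)e\Big(r\Big(u\cdot v+\frac{a_0}j\Big)\Big).
\end{equation}
There are $O(N)$ vectors $u$, and the sum over $r$ is $O(Q)$. By Poisson summation, that sum is smaller than any power of $Q$ unless $u\cdot v+a_0/j$ is within $J^2/Q$ of an integer.

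Put $Q_1=Q/J^3$. For each remaining $u$, the vector $ju$ has norm at most $1/Q_1$, and $ju\cdot v$ is within $1/Q_1$ of an integer. This gives a non-zero vector of norm at most $2$ in $\Gamma=Q_1\Lambda_{g,v}$, and distinct $u$ give distinct vectors. The dual of $\Gamma$ has covolume $\asymp N/Q_1^{n+1}=o(1)$. By Lemma \ref{lem:transfer}, the number of remaining $u$ is
\[
\ll\Theta_X(g,v),\qquad\text{where }X\asymp(N/Q_1)^{1/n}\text{ is independent of }g\text{ and }v .
\]
Since $u\cdot a_2\in\Z$, this number is also $\ll\Theta_X(g,v+a_2/j)$.

We use the geometric mean of these two bounds in \eqref{eq:circle}, integrate over $g$, and apply Cauchy--Schwarz and Lemma \ref{lem:major}. After summing over $j$ and the characters, the total is
\[
\ll Q^{1+\varepsilon}J^{2n+2}\bigg(\Big(\frac N{Q_1^{n+1}}\Big)^{1/n}+\frac{Y+Y'}{Q_1}\bigg)\ll Q^{1+\varepsilon}J^{2n+7}Q^{-\delta/n}=\frac{Q^{1+\varepsilon}}J .
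\]
This proves \eqref{eq:als} with the continuous spectrum included on the left side.

\subsection{Removing the Eisenstein series}
By \eqref{eq:grh} with $\ell=1$ and Cauchy--Schwarz, Theorem \ref{thm:als} now follows from the next lemma. As in the work of Lindenstrauss and Venkatesh \cite{LV}, we detect Eisenstein series by relations among their Hecke parameters.

\begin{lemma}\label{lem:eis}
Let $q\asymp Q$, and let $B$ be as in \eqref{eq:adm} with $Y\ll Q^{1-\delta}$. For some $c'=c'(n)>0$,
\[
\int_{\pi\ \mathrm{not\ cuspidal}}\cc(\pi)\,|B(\pi)|^2\,\d\omega_\chi\ll\frac{Q^{-c'\delta}}{\phi(q)} .
\]
\end{lemma}

\begin{proof}
First let $H$ have length at most $Z\le Q^{1-\delta/3}$, and involve only tuples with $m_n=1$. We claim that, for every $A$,
\begin{equation}\label{eq:short}
\int\cc(\pi)^A|H(\pi)|^2\,\d\omega_\chi\ll_A Q^\varepsilon\|H\|^2/\phi(q).
\end{equation}
Split $H$ into dyadic lengths and use \eqref{eq:trace}. If $y'\equiv zy\pmod q$, then $y\wedge y'=q\,y\wedge u$ for some $u\in\Lambda_g$. If this is non-zero, its norm is $\gg q\lambda_1\lambda_2\gg q/Z$, which contradicts $|y|,|y'|\le C_0$. So $y$ and $y'$ are parallel. Both have content $1$, so $y'=\pm y$. Now \eqref{eq:short} follows from Lemma \ref{lem:lattice}(iii) and \eqref{eq:casimir}. Taking $H=B$, we may discard the $\pi$ with $\cc(\pi)>Q^\varepsilon$.

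For $p\nmid q$, let $A_p(\pi)$ be the Satake matrix. Then $\det A_p(\pi)=\theta(p)$, where $\theta$ is a primitive character modulo $q$ that depends only on $\chi$. If $\pi$ is not cuspidal, write $\pi=\sigma\boxplus\sigma'$, with $\sigma$ of degree $k$ and $1\le k<n$. The conductors of $\sigma$ and $\sigma'$ have product $q$, and they are coprime because $\theta$ is primitive. Hence $\det A_p(\sigma)=\theta_1(p)p^{it}$, where $\theta_1$ is the component of $\theta$ at a divisor of $q$, and $t\ll\cc(\pi)$ is real. There are $O(Q^\varepsilon)$ choices of $(k,\theta_1)$. Fix one of them.

With $z=\theta_1(p)p^{it}$, consider the symmetric Laurent polynomial
\[
R_p(A)=\det\big(z-\wedge^kA\big)\det\big(z^{-1}-\wedge^kA^{-1}\big).
\]
It vanishes at $A_p(\pi)$ for the value of $t$ belonging to $\pi$. On the unitary matrices of determinant $\theta(p)$, it is non-negative and not identically zero. By compactness, its mean $r_p$ over them is $\gg1$. On all matrices of this determinant we can write $R_p=r_p+X_p$. Here $X_p$ is a combination of the $s_\m$ with $m_n=1$ and $1\ne|\m|\mid p^{C_2}$, for some $C_2=C_2(n)$. Its coefficients are Laurent polynomials in $z$, of bounded degree and size.

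Let $P=Q^{\delta/(2C_2)}$, and let $\mathcal A_t=\sum X_p$ over the primes $P<p\le2P$ with $p\nmid q$. Every $\pi$ under consideration has $|\mathcal A_t(\pi)|\gg P/\log Q$ for some $t\ll Q^\varepsilon$.

In $B\mathcal A_t$, replace $x_{p,1}\cdots x_{p,n}$ by $\theta(p)$ for these primes. This gives a polynomial $H$ as in \eqref{eq:short}. Its squared norm is the mean of $|B\mathcal A_t|^2$ when the unitary matrices at these primes are conditioned to have determinant $\theta(p)$. In that model the $X_p$ are independent and bounded, with mean zero, and the $\bla(m)$ are still orthonormal.

Let $B_d$ be the part of $B$ with $d\mid m$. For $p\ne p'$, the mean of $\bla(m)\overline{\bla(m')}X_p\overline{X_{p'}}$ vanishes unless $pp'\mid mm'$. Therefore
\[
\|H\|^2\ll P+\sum_{p\ne p'}\big(\|B_p\|\,\|B_{p'}\|+\|B_{pp'}\|\big)\ll P\log Q ,
\]
by Cauchy--Schwarz, since each $m$ has $O(\log Q)$ prime factors. The same holds for $\partial_t\mathcal A_t$, with an extra factor $\log^2Q$. By Sobolev's inequality in $t$ and \eqref{eq:short}, the integral in the lemma is $\ll Q^\varepsilon/(P\phi(q))$.
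\end{proof}

\section{The asymptotic formula for $F_n(\alpha)$}\label{sec:zeros}
In this section we prove Theorem \ref{thm:main}. Since $F_n$ is even, we take $0\le\alpha\le\Delta$. Put $N=Q^\alpha$ and $\LL=\log Q$, and write
\[
\langle a\rangle:=\frac1\Sigma\sum_qW(q/Q)\sum_{\pi\in\mathcal F_n(q)}\omega(\pi)a(\pi),\qquad
\Sigma:=\|f_\infty\|^2\sum_qW(q/Q)\frac{\phi^*(q)}{\phi(q)}\asymp Q .
\]
By Theorem \ref{thm:als} and \eqref{eq:casimir}, we have $\langle1\rangle\sim1$ and $\langle\cc^A\rangle\ll_A1$.

The coefficients of $-L'/L(s,\pi)$ are $-(\mu_\pi\log)*\lambda_\pi$. So the explicit formula reads
\begin{equation}\label{eq:explicit}
\sum_j\widetilde\Phi(i\gamma_j)N^{i\gamma_j}=\Phi(N)\log q+P_N(\pi)+O(\log\cc(\pi)),\qquad
P_N:=\sum_{d,m}\frac{\bmu(d)\bla(m)\log d}{\sqrt{dm}}\,\Phi\Big(\frac{dm}N\Big).
\end{equation}
The error term contains the gamma factors and the dual sum, which has $O(1)$ terms. The same formula, with $\widetilde\Phi^2$ and $N=1$, gives $N_\Phi(Q)\sim\Sigma\|\Phi\|^2\LL$.

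If $\Phi(N)\ne0$, then $P_N(\pi)\ll1$. Hence the cross terms with $\Phi(N)\log q$ contribute to $F_n$ only
\[
O(|\Phi(N)|)=O\big(\Phi(N)^2\LL^{1/2}+\LL^{-1/2}\big).
\]
It therefore suffices to prove that, uniformly in $\alpha$,
\begin{equation}\label{eq:goal}
\langle|P_N|^2\rangle=\big(\min\{\alpha,1\}+o(1)\big)\|\Phi\|^2\LL .
\end{equation}

\subsection{The main term}
For a real $\rho\in C_c^\infty(\R)$, let
\[
G_\rho:=\sum_{d,m}\frac{\bmu(d)\bla(m)}{\sqrt{dm}}\,\rho\Big(\frac{\log d}\LL\Big)\Phi\Big(\frac{dm}N\Big).
\]
Suppose that only $m\ll Q^{1-\delta}$ occur, where $0<\delta<n+1-\Delta$. Apply a smooth dyadic partition in $d$, a dyadic partition in $m$, and Mellin inversion to $\Phi$. This writes $G_\rho$ as a superposition of admissible polynomials, of total mass $\LL^{O(1)}$. By Theorem \ref{thm:als}, $\langle|G_\rho|^2\rangle$ is then a weighted average of the numbers $\E_q|G_\rho|^2$, up to $O(Q^{\varepsilon-c\delta})$. These are found by a computation familiar from Selberg's sieve (compare \cite{Gr}).

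\begin{lemma}\label{lem:diag}
Uniformly in $q$, in $\frac12\le\alpha\le\Delta$, and for $\rho$ in a bounded subset of $C_c^\infty(\R)$,
\[
\E_q|G_\rho|^2=\frac{\|\Phi\|^2}\LL\int_0^\alpha\rho'(x)^2\,\d x+O(\LL^{-3/2}).
\]
\end{lemma}

\begin{proof}
Write $\rho(\log d/\LL)=\int\widehat\rho(\xi)d^{-a}\,\d\xi$ with $a=-2\pi i\xi/\LL$. In the conjugate factor use $\xi'$ and $b=-2\pi i\xi'/\LL$. Terms with different values of $l=dm$ are orthogonal, so
\[
\E_q|G_\rho|^2=\iint\widehat\rho(\xi)\widehat\rho(\xi')\sum_l\frac{r_{a,b}(l)}l\,\Phi\Big(\frac lN\Big)^2\,\d\xi\,\d\xi' .
\]
Here $r_{a,b}$ is multiplicative and bounded by $\tau_{2n}^2$. The trace has mean square $1$ on both $\mathrm U(n)$ and $\mathrm U(n-1)$, so $r_{a,b}(p)=(1-p^{-a})(1-p^{-b})$. Thus
\[
\sum_l\frac{r_{a,b}(l)}{l^{1+s}}=\frac{\zeta(1+s)\zeta(1+s+a+b)}{\zeta(1+s+a)\zeta(1+s+b)}\,E(s;a,b).
\]
The Euler product $E$ is holomorphic and bounded, uniformly in $q$, for $\re s\ge-\frac14$ and $|\re a|,|\re b|\le\frac1{20}$. Also $E(s;0,0)=1$.

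The sum over $l$ is trivially $\LL^{O(1)}$. By the decay of $\widehat\rho$, we may therefore assume that $|a|,|b|\le\LL^{-1/2}$. Apply Mellin inversion to $\Phi^2$ and move to $\re s=-\frac14$, with an error $O(N^{-1/4})$. Near $s=0$ the integrand is
\[
\frac{(s+a)(s+b)}{s(s+a+b)}\,N^sh(s),\qquad h(0)=\|\Phi\|^2+O(\LL^{-1/2}),\quad h'(s)\ll1 .
\]
The residues add up to
\[
ab\,\frac{h(0)-N^{-a-b}h(-a-b)}{a+b}=ab\Big(\|\Phi\|^2\int_0^{\log N}e^{-(a+b)x}\,\d x+O(\LL^{1/2})\Big).
\]
Since $\int\widehat\rho(\xi)\,a\,e^{-ax}\,\d\xi=-\rho'(x/\LL)/\LL$, the lemma follows.
\end{proof}

\subsection{The transition range}
Theorem \ref{thm:als} does not cover the terms with $m$ close to $Q$. For these we use the functional equation, which gives
\begin{equation}\label{eq:voronoi}
\sum_m\frac{\lambda_\pi(m)}{\sqrt m}\Phi\Big(\frac mX\Big)=\epsilon_\pi\sum_m\frac{\overline{\lambda_\pi(m)}}{\sqrt m}\Phi_\pi\Big(\frac{mX}Q\Big),
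\end{equation}
where $|\epsilon_\pi|=1$ and
\[
\Phi_\pi(x)=\frac1{2\pi i}\int_{(2)}\widetilde\Phi(s)\Big(\frac qQ\Big)^s\frac{L_\infty(\frac12+s,\widetilde\pi)}{L_\infty(\frac12-s,\pi)}\,x^{-s}\,\d s .
\]
Put $c_1=1/(2n^2+2)$. The integrand is holomorphic for $\re s\ge-c_1$. By Stirling's formula, for $l\ge0$ and $A>0$,
\begin{equation}\label{eq:decay}
x^l\Phi_\pi^{(l)}(x)\ll_{l,A}\cc(\pi)^{O_{l,A}(1)}\min\{x^{c_1},x^{-A}\}.
\end{equation}

\begin{lemma}\label{lem:transition}
Fix a real smooth $\varrho$ supported in $[-2,2]$. Let $\delta>0$ be small in terms of $n$, and put $\rho_0(x)=\varrho((x-\alpha+1)/\delta)$. For $Q\ge Q_0(\delta)$ and $\frac12\le\alpha\le\Delta$,
\[
\langle|G_{\rho_0}|^2\rangle\ll\delta^{-3/2}\LL^{-1},
\]
with an implied constant independent of $\delta$.
\end{lemma}

\begin{proof}
Put $D_1=N/Q$ and $\sigma=1/(\delta\LL)$. Apply \eqref{eq:voronoi} with $X=N/d$. By a smooth dyadic partition and Mellin inversion,
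\[
\Phi_\pi(x)=\sum_{j\in\Z}\int_\R a_j(t,\pi)\,V_t(x/2^j)\,\d t,\qquad V_t(x)=V(x)x^{it},
\]
for a fixed smooth $V$ supported in $[\frac12,2]$. By \eqref{eq:decay},
\[
a_j(t,\pi)\ll_A\cc(\pi)^{O_A(1)}(1+|t|)^{-10}\min\{2^{c_1j},2^{-Aj}\}.
\]
Taking $A$ large, we see that the terms with $2^j>Q^\delta$ contribute $O_\delta(Q^{-1})$ to the mean square. For the others take $A=c_1$. By Cauchy--Schwarz, their sum has squared modulus
\[
\ll\cc(\pi)^{O(1)}\sum_{2^j\le Q^\delta}2^{-c_1|j|}\int_\R\frac{|T_{j,t}(\pi)|^2}{(1+|t|)^{10}}\,\d t ,
\]
with constants independent of $\delta$, where
\[
T_{j,t}=\sum_m\frac{\overline{\bla(m)}}{\sqrt m}M_m,\qquad
M_m=\sum_d\frac{\bmu(d)}{\sqrt d}\,\varrho\Big(\sigma\log\frac d{D_1}\Big)V_t\Big(\frac{mD_1}{2^jd}\Big).
\]
By \eqref{eq:casimir}, we may ignore the power of $\cc(\pi)$.

Only $d\ll Q^{n+2\delta}$ and $m\ll2^jQ^{2\delta}\le Q^{3\delta}$ occur. In particular, we may assume $|j|\ll\delta\LL$. Now
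\[
|T_{j,t}|^2=\sum_{m,m'}\frac1{\sqrt{mm'}}\,\big(M_m\bla(m')\big)\overline{\big(M_{m'}\bla(m)\big)} .
\]
Each bracket is $O((1+|t|)^2)$ times an admissible polynomial, and both have length $\asymp mm'D_1/2^j\ll Q^{n+5\delta}$. Apply Theorem \ref{thm:als} with $\frac12$ in place of $\delta$. It shows that $\langle|T_{j,t}|^2\rangle$ is an average of $\E_q|T_{j,t}|^2$, up to $O((1+|t|)^4Q^{3\delta-c/2})$. This error is acceptable for small $\delta$.

To bound $\E_q|T_{j,t}|^2$, write $\varrho(x)=\int\varrho_1(\xi)e^{-(1+\delta+i\xi)x}\,\d\xi$. The function $\varrho_1$ decays rapidly, uniformly in $\delta$. Put $a=\sigma(1+\delta+i\xi)$, and apply Mellin inversion to $V_t$ on the line $\re s=\sigma$. The weight in $T_{j,t}$ becomes an integral of
\[
2^{js}D_1^{a-s}\,d^{-(a-s)}m^{-s}
\]
against $\varrho_1(\xi)\widetilde V(s+it)$. Since $\re(a-s)=1/\LL$, we have $2^{js}D_1^{a-s}\ll1$. Use variables $a',s',d',m'$ in the conjugate factor, and put $z=s+\overline{s'}$.

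The mean of $\bmu(d)\overline{\bla(m)}\,\overline{\bmu(d')}\bla(m')$ vanishes unless $dm'=d'm$. So the resulting Dirichlet series converges absolutely. Its Euler factors are
\[
1+p^{-1-z}+p^{-1-(a+\overline{a'}-z)}-p^{-1-a}-p^{-1-\overline{a'}}+O(p^{-2}).
\]
Since $1/\zeta(1+a)\ll|a|$ for $\re a>0$, the series is $\ll|aa'|\,|\zeta(1+z)\zeta(1+a+\overline{a'}-z)|$.

Here $\re z=2\sigma$ and $\re(a+\overline{a'}-z)=2/\LL$. Also $\zeta(1+w)\ll|w|^{-1}+\log(2+|w|)$ for $\re w>0$. By Cauchy--Schwarz, the integral of the two zeta factors against $|\widetilde V(s+it)\widetilde V(s'+it)|$ is $\ll(\LL/\sigma)^{1/2}(1+|\xi|+|\xi'|)$, uniformly in $t$. Therefore
\[
\E_q|T_{j,t}|^2\ll\sigma^2(\LL/\sigma)^{1/2}=\delta^{-3/2}\LL^{-1}.\qedhere
\]
\end{proof}

\subsection{Conclusion}
We now prove \eqref{eq:goal}. If $\alpha\le\frac12$, Theorem \ref{thm:als} applies to $P_N$ directly, as it did to $G_\rho$. After the convolution is carried out, $P_N$ is a sum over prime powers with orthogonal terms. By the prime number theorem,
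\[
\E_q|P_N|^2=\sum_p\frac{\log^2p}p\,\Phi\Big(\frac pN\Big)^2+O(1)=\|\Phi\|^2\log N+O(1).
\]

Let $\alpha\ge\frac12$. Since $\bmu*\bla$ is supported at $1$ and $\Phi(1/N)=0$, we may replace $\log d$ in $P_N$ by $\log d-(\alpha-1)\LL$. Fix a smooth $\eta$ with $\eta(x)=0$ for $x\le1$ and $\eta(x)=1$ for $x\ge2$. Take a small $\delta<n+1-\Delta$, and put
\[
\rho_\pm(x)=(x-\alpha+1)\,\eta\Big(\pm\frac{x-\alpha+1}\delta\Big),\qquad\varrho(x)=x\big(1-\eta(x)-\eta(-x)\big).
\]
We may cut off $\rho_\pm$ smoothly outside $[-1,n+2]$ without changing any sum. Then
\[
P_N=\LL\big(G_{\rho_+}+\delta\,G_{\rho_0}+G_{\rho_-}\big).
\]
In $G_{\rho_-}$ we have $N/d\ge Q^{1+\delta}$, so this term is negligible by \eqref{eq:voronoi} and \eqref{eq:decay}. By Lemma \ref{lem:transition}, $\langle|\LL\delta G_{\rho_0}|^2\rangle\ll\delta^{1/2}\LL$. In $G_{\rho_+}$ we have $m\ll Q^{1-\delta}$, so Theorem \ref{thm:als} and Lemma \ref{lem:diag} give
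\[
\langle|\LL G_{\rho_+}|^2\rangle=\big(\min\{\alpha,1\}+O(\delta)+o(1)\big)\|\Phi\|^2\LL .
\]
The last two implied constants do not depend on $\delta$. Apply the triangle inequality, and let $Q\to\infty$ and then $\delta\to0$. This proves \eqref{eq:goal}, and hence Theorem \ref{thm:main}. \qed

\section{Consequences via Fourier analysis}\label{sec:fourier}
\subsection{Proof of Corollary \ref{cor}}
These deductions follow \cite{Mo,Ga,CCCM,QH}. Let $1\le\Delta<n+1$, and let $g\in L^1(\R)$ be continuous and even, with $\widehat g$ supported in $[-\Delta,\Delta]$. By Fourier inversion,
\begin{equation}\label{eq:conv}
\int_\R F_n(\alpha,Q)\,\widehat g(\alpha-\xi)\,\d\alpha=g(0)+\mathcal R\big(g(u)\cos2\pi\xi u\big).
\end{equation}
Taking $\xi=0$ and using Theorem \ref{thm:main}, we get
\begin{equation}\label{eq:pcc}
\mathcal R(g)=\int_\R g(u)\Big\{1-\Big(\frac{\sin\pi u}{\pi u}\Big)^2\Big\}\,\d u+o(1).
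\end{equation}
In each part we let $\Delta\to n+1$ at the end.

For (i), use Selberg's majorant and minorant of $\mathbf 1_{[-\beta,\beta]}$ (see \cite{Va}). Their Fourier transforms are supported in $[-\Delta,\Delta]$, and each lies at $L^1$-distance $1/\Delta$ from the indicator. The density in \eqref{eq:pcc} lies in $[0,1]$, so (i) follows.

Next take $g(u)=(\sin\pi\Delta u/(\pi\Delta u))^2$, so that $\Delta\,\widehat g(\alpha)=\max\{1-|\alpha|/\Delta,0\}$. Then \eqref{eq:pcc} gives $\mathcal R(g)=1/(3\Delta^2)+o(1)$. Each index $j$ belonging to a multiple zero contributes at least $\widetilde\Phi(i\gamma_j)^2$ to the sum defining $\mathcal R(g)$. This proves (ii).

For the upper bound in (iii), majorize $\mathbf 1_{[b,b+\ell]}$ by $\lceil\ell/\Delta\rceil+1$ translates of $\Delta\widehat g$. By \eqref{eq:conv}, each contributes at most $\Delta(1+\mathcal R(g))$.

For the lower bound, let $J=\lfloor(b+\ell)/\Delta\rfloor-1$. The sum of $\Delta\widehat g(\alpha-j\Delta)$ over $|j|\le J$ minorizes $\mathbf 1_{[-b-\ell,b+\ell]}$. The Dirichlet kernel $\sum_{|j|\le J}\cos jx$ has minimum $c_0(2J+1)+O(1)$; see \cite[(2.37)]{CCCM}. So \eqref{eq:conv} gives
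\[
2\int_0^{b+\ell}F_n(\alpha,Q)\,\d\alpha\ge\Delta(2J+1)\big(1+c_0\mathcal R(g)\big)-O(1).
\]
Finally, $\int_0^bF_n(\alpha,Q)\,\d\alpha\ll_b1$ by the argument for the upper bound. \qed

\subsection{$\Gamma_1(q)$-analogues: proof of Theorem \ref{thm:hol}}
Let $n=2$. Let $w_k$ be the lowest weight vector in the $\overline\psi$-Whittaker model of the discrete series of weight $k$. In the Iwasawa coordinate $y$, it equals $|y|^{k/2}e^{-2\pi|y|}$ on one half-line and vanishes on the other. Its Casimir eigenvalue is $E_k=\frac k2(1-\frac k2)$.

Fix $\eta\in C_c^\infty(\R)$ with $\eta\ge0$ and $\eta=1$ near $0$. Put
\[
f_\infty^{(j)}=\overline{w_k}\cdot\eta\Big(\frac{\log|y|}j\Big),\qquad g^{(j)}=(\Omega-E_k)f_\infty^{(j)},
\]
where $\Omega$ is the Casimir operator. Both $w_k$ and $y\partial_yw_k$ lie in $L^2(\d y/y^2)$. Hence $\|f_\infty^{(j)}\|\to\|w_k\|$ and $\|g^{(j)}\|\to0$ as $j\to\infty$.

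Take $f_\infty=f_\infty^{(j)}$. If $\pi$ comes from a holomorphic newform $\varphi$ of weight $k$, then \eqref{eq:weight} equals $C_j/(\phi(q)\|\varphi\|^2)$, where $C_j>0$ depends only on $j$ and $k$. Indeed, the squared adelic norm of $\varphi$ is a fixed multiple of $\|\varphi\|^2/\iota(q)$.

Any other $\pi$ with $\omega(\pi)\ne0$ also has a vector of weight $k$. Its Casimir eigenvalue is then either positive, or equal to $E_l$ with $2\le l\le k-2$. In both cases it differs from $E_k$ by at least $\frac34$. So $\omega(\pi)$ is at most $\frac{16}9$ times the weight formed from $g^{(j)}$.

By Section \ref{sec:zeros}, the main terms of $N_\Phi(Q)$ and of $N_\Phi(Q)F_2(\alpha,Q)$ depend on $f_\infty$ only through the factor $\|f_\infty\|^2$. Hence the other $\pi$ alter these main terms by a proportion $O(\|g^{(j)}\|^2)$. The constant $C_j$ cancels in the quotient. Letting $Q\to\infty$ and then $j\to\infty$, we obtain Theorem \ref{thm:main} for the holomorphic family. The proof of Corollary \ref{cor} applies unchanged. \qed

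\begin{thebibliography}{99}
\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.
\bibitem{BCL} S. Baluyot, V. Chandee and X. Li, \emph{Low-lying zeros of a large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.
\bibitem{Bl} V. Blomer, \emph{Density theorems for $\GL(n)$}, Invent. Math. 232 (2023).
\bibitem{BM} F. Brumley and D. Mili\'cevi\'c, \emph{Counting cusp forms by analytic conductor}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem{CCCM} E. Carneiro, V. Chandee, A. Chirre and M. B. Milinovich, \emph{On Montgomery's pair correlation conjecture: a tale of three integrals}, J. Reine Angew. Math. 786 (2022).
\bibitem{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
\bibitem{CKL} V. Chandee, K. Klinger-Logan and X. Li, \emph{Pair correlation of zeros of $\Gamma_1(q)$ $L$-functions}, Math. Z. 302 (2022).
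\bibitem{CLL} V. Chandee, Y. Lee and X. Li, \emph{The $n$th centered moments of a large orthogonal family of automorphic $L$-functions}, arXiv:2510.07647.
\bibitem{CLLR} V. Chandee, Y. Lee, S.-C. Liu and M. Radziwi\l\l, \emph{Simple zeros of primitive Dirichlet $L$-functions and the asymptotic large sieve}, Q. J. Math. 65 (2014).
\bibitem{CGL} A. Chirre, F. Gon\c calves and D. de Laat, \emph{Pair correlation estimates for the zeros of the zeta function via semidefinite programming}, Adv. Math. 361 (2020).
\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176.
\bibitem{Ga} P. X. Gallagher, \emph{Pair correlation of zeros of the zeta function}, J. Reine Angew. Math. 362 (1985).
\bibitem{Gr} S. Graham, \emph{An asymptotic estimate related to Selberg's sieve}, J. Number Theory 10 (1978).
\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).
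\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem{LV} E. Lindenstrauss and A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).
\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2 (1999).
\bibitem{Mi} M. Miyauchi, \emph{Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).
\bibitem{MW2} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem{Mo} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. 24 (1973).
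\bibitem{MS} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004).
\bibitem{Oz} A. E. \"Ozl\"uk, \emph{On the $q$-analogue of the pair correlation conjecture}, J. Number Theory 59 (1996).
\bibitem{PT} A. Pascadi and J. Thorner, \emph{Large sieves for $\GL_n$ and applications}, arXiv:2508.14888.
\bibitem{QH} O. E. Quesada-Herrera, \emph{On the $q$-analogue of the pair correlation conjecture via Fourier optimization}, Math. Comp. 91 (2022).
\bibitem{Sh} T. Shintani, \emph{On an explicit formula for class-$1$ ``Whittaker functions'' on $\GL_n$ over $\mathfrak P$-adic fields}, Proc. Japan Acad. 52 (1976).
\bibitem{TZ} J. Thorner and A. Zaman, \emph{An unconditional $\GL(n)$ large sieve}, Adv. Math. 378 (2021).
\bibitem{Va} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. 12 (1985).
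\end{thebibliography}

\end{document}
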